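\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
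\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bV}{\mathbf V}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\id}{id}

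\begin{document}

\title[Nilpotence and thick ideals for global spectra]{Exotic primes and the failure of the nilpotence and thick subcategory theorems for global spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nilpotence theorem and the thick subcategory theorem, which hold for genuine $G$-spectra for every finite group $G$, both fail for global spectra, even rationally. No further homology theories with a K\"unneth isomorphism can repair this: we classify the rational ones as the geometric fixed points for profinite groups, and none of these detects our counterexamples.

We then show that the Balmer spectrum of global spectra has an open subset surjecting onto affine $r$-space over $\Q$ for every $r$, in such a way that the primes coming from groups account for exactly the integer points. Finally, we prove that it is undecidable whether a compact rational global spectrum generates the unit ideal.
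\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many equivariant cohomology theories, like $K$-theory or bordism, exist for all finite groups at once, and Schwede's \emph{global spectra} \cite{Sch18} are the objects representing such theories. Cnossen, Lenz, and Linskens \cite{CLLa,CLLb} have made precise how close these are to classical equivariant spectra. Both form free equivariantly stable global categories, and the only difference is whether one asks for left adjoints to restriction along all homomorphisms or just along the injective ones. Moreover, genuine $G$-spectra embed into $G$-global spectra, while global spectra are a partially lax limit of the categories of $G$-spectra \cite{LNP,Lin24}. This raises the question of how much of the structure theory of equivariant spectra carries over to the global world.

For a fixed finite group $G$, that structure theory rests on two results. Let us write $\Phi^H$ for geometric fixed points, and let us use the term \emph{Morava $K$-theory} for any $K(n)$ with $0\le n\le\infty$, at any prime. The \emph{nilpotence theorem} says that a map of compact $G$-spectra is smash nilpotent if it vanishes in all the theories $K_*\Phi^H$. The \emph{thick subcategory theorem} says that the thick tensor ideal generated by a compact $G$-spectrum only depends on which of these theories vanish on it. For the trivial group these are due to Devinatz, Hopkins, and Smith \cite{DHS,HS}, and in general to Balmer and Sanders \cite{BS}. Which patterns of vanishing occur has recently been determined by Burklund, Hausmann, Levy, and Meier \cite{BHLM}.

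The geometric fixed point functors for global spectra are again symmetric monoidal and jointly conservative. Nevertheless, as our first main result we show that both theorems break down globally:

\begin{introthm}[Failure of the nilpotence and thick subcategory theorems, Theorem~\ref{thm:integral}]\label{intro:A}
\leavevmode
\begin{enumerate}
\item There is a map $f$ of compact global spectra such that $K_*\Phi^Gf=0$ for every finite group $G$ and every Morava $K$-theory $K$, while no smash power of $f$ is null, even rationally.
\item There is a compact global spectrum $X$ such that $K_*\Phi^GX\ne0$ for all $G$ and $K$, while the thick tensor ideal generated by $X$ does not contain the sphere, even rationally.
\end{enumerate}
\end{introthm}

One might suspect that we have merely forgotten some of the `fields' of global homotopy theory. There are indeed more of them, but they do not help. Write $\cK$ for the homotopy category of compact rational global spectra.

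\begin{introthm}[Classification of K\"unneth theories, Theorems~\ref{thm:kunneth} and~\ref{thm:rational}]\label{intro:B}
Every symmetric monoidal homology theory on $\cK$ with values in graded vector spaces over an algebraically closed field is given by the geometric fixed points for some \emph{profinite} group. The examples in Theorem~\ref{intro:A} can be chosen so that each of these theories vanishes on $f_\Q$ and none of them vanishes on $X_\Q$.
\end{introthm}

In particular, the Balmer spectrum $\Spc(\cK)$ contains \emph{exotic} primes, which are not the kernel of any such theory. Our next result shows that there are a great many of them. Roughly speaking, the groups sit inside $\Spc(\cK)$ like the integer points sit inside an algebraic variety.

\begin{introthm}[Murphy's law, Theorem~\ref{thm:murphy} and Corollary~\ref{cor:murphy}]\label{intro:C}
For every $r\ge1$ there is a quasi-compact open subset $U_r\subset\Spc(\cK)$ with a surjective spectral map
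\[
\rho\colon U_r\to\mathbb A^r_\Q
\]
under which the primes coming from finite groups, and likewise those coming from profinite groups, have image exactly $\Z^r$. Moreover, one can associate an object $Y_Z\in\cK$ to every closed subset $Z\subset\mathbb A^r_\Q$ such that:
\begin{enumerate}
\item $Y_Z$ lies in the thick tensor ideal generated by $Y_{Z'}$ if and only if $Z\subset Z'$.
\item $\Phi^GY_{Z'}=0$ implies $\Phi^GY_Z=0$ for all finite $G$ if and only if $Z\cap\Z^r\subset Z'\cap\Z^r$.
\end{enumerate}
\end{introthm}

Finally, no effective classification of thick ideals by any other invariant is possible:

\begin{introthm}[Undecidability, Theorem~\ref{thm:undecidable}]\label{intro:D}
There is no algorithm deciding whether a given object of $\cK$ generates the unit ideal. Neither is there an algorithm deciding for given $X,Y\in\cK$ whether $\Phi^GX=0$ implies $\Phi^GY=0$ for all finite groups $G$.
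\end{introthm}

We prove all of these results for global spectra with respect to any family of finite groups that is closed under subquotients and products and contains at least one group that is not nilpotent. The family generated by $\Sigma_3$ is already enough. Theorem~\ref{intro:A} also holds for the family of all compact Lie groups, see Remark~\ref{rk:lie}.

\subsection*{Graphs in global homotopy theory}
The source of these phenomena is that compact global spectra can `count quotients.' For every finite group $H$ there is an object of $\cK$ whose geometric fixed points at $G$ have as a basis the set $n_H(G)$ of normal subgroups of $G$ with quotient isomorphic to $H$. Our key technical result is that these sets, and the natural maps between them, can be arbitrarily complicated:

\begin{introthm}[Theorem~\ref{thm:graphs}]\label{intro:E}
There are finite groups $H,H'$ and natural maps $s,t\colon n_{H'}\to n_H$ such that every directed graph without loops is isomorphic to $n_{H'}(\Gamma)\rightrightarrows n_H(\Gamma)$ for some profinite group $\Gamma$, which is finite if the graph is.
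\end{introthm}

Linear algebra on graphs thereby becomes part of global homotopy theory, and each consistent way of summing over the vertices of a graph yields a tensor functor out of $\cK$. The geometric fixed points correspond to finite sums. Theorem~\ref{intro:A} comes from absolutely convergent sums over an infinite ray: the map $f$ has a nullhomotopy at every group, but this grows exponentially along the graph, and $f$ even becomes invertible after $\ell^1$-completion. Theorem~\ref{intro:C} comes from sums over a path whose length is a formal variable.

\subsection*{Relation to other work}
Rational global spectra were described algebraically by Schwede \cite{Sch18} and Wimmer \cite{Wim}, and the resulting abelian category was studied by Pol and Strickland \cite{PS}. The closest earlier work is that of Barrero, Barthel, Pol, Strickland, and Williamson \cite{BBPSWa,BBPSWb}, who initiated the tensor triangular geometry of $\cK$. They compute the Balmer spectrum for several families, including elementary abelian $p$-groups, cyclic groups, and abelian $p$-groups of bounded rank, and primes attached to profinite groups already appear in their work. The family of all finite groups is not covered by these computations.

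The idea of coding graphs in profinite groups goes back to work of Cherlin, van den Dries, and Macintyre and of Ershov on the model theory of fields, see \cite{CDM} and \cite[Chapter~28]{FJ}. We use a different coding, which is available in every non-nilpotent family. Interpolating a sequence of finite structures to a tensor category over a polynomial ring is an idea of Deligne \cite{Del}, developed further by Knop \cite{Kno} and by Harman and Snowden \cite{HSn}. We borrow the name `Murphy's law' from Vakil \cite{Vak}.

\subsection*{Outlook}
We do not determine the fibers of the map $\rho$, and our methods say nothing about families of nilpotent groups. In particular, we leave open whether there is a chromatic thick subcategory theorem for $p$-local global spectra with respect to the family of finite $p$-groups.

\subsection*{Organization}
In Section~\ref{sec:prelim} we recall the algebraic model for rational global spectra and introduce global sets. We classify K\"unneth theories in Section~\ref{sec:kunneth} and prove Theorem~\ref{intro:E} in Section~\ref{sec:graphs}. Section~\ref{sec:analytic} contains the counterexamples, completing the proofs of Theorems~\ref{intro:A} and~\ref{intro:B}. Theorem~\ref{intro:C} is the subject of Section~\ref{sec:diophantine}, and in the final section we prove Theorem~\ref{intro:D}.

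\subsection*{Conventions}
A \emph{tt-category} is a tensor triangulated category, and a \emph{tt-functor} is an exact symmetric monoidal functor. We write $\one$ for the unit and $\langle X\rangle$ for the thick tensor ideal generated by $X$. Complexes are graded homologically. We tacitly replace essentially small categories by small ones.

\section{Preliminaries on rational global spectra}\label{sec:prelim}

Throughout, we fix a \emph{family} $\cU$, by which we mean a non-empty class of finite groups closed under isomorphisms, subgroups, quotients, and finite products. `Global spectrum' will always mean $\cU$-global spectrum in the sense of \cite[Chapter~4]{Sch18}. The global stable homotopy category is compactly generated by the suspension spectra $\Sigma^\infty_+B_{\mathrm{gl}}H$ for $H\in\cU$. As in the introduction, $\cK$ denotes the tt-category of compact objects in its rationalization.

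\subsection{The algebraic model}
Write $\Out_\cU$ for the category of groups in $\cU$ and conjugacy classes of surjective homomorphisms. Let $\Mod(\cU)$ be the category of functors from $\Out_\cU^{\mathrm{op}}$ to $\Q$-vector spaces, with the pointwise tensor product.

\begin{theorem}[Schwede, Wimmer]\label{thm:model}
The homotopy category of rational global spectra is equivalent as a tt-category to the derived category of $\Mod(\cU)$. Under this equivalence, the homology of $X$ at $G\in\cU$ is $\pi_*\Phi^GX$, with functoriality given by inflation.
\end{theorem}

See \cite[Theorems~4.5.29 and~4.5.35]{Sch18} and \cite{Wim}, as well as \cite{PS,BBPSWa} for this formulation.

The linearized representable functors are finitely generated projective generators of $\Mod(\cU)$. Writing $\cP\subset\Mod(\cU)$ for the full subcategory of finitely generated projectives, we can and will therefore identify $\cK$ with the homotopy category $K^b(\cP)$ of bounded complexes.

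\subsection{Global sets}
The objects of $\cP$ that we care about come with preferred bases.

\begin{definition}
Let $e_G$ be the presheaf of sets on $\Out_\cU$ represented by $G$, and for a subgroup $U\subset\Out(G)$ let $e_{G,U}\coloneqq e_G/U$. A \emph{global set} is a presheaf isomorphic to a finite coproduct of presheaves of the form $e_{G,U}$. We write $\cS$ for the full subcategory of global sets.
\end{definition}

Each $e_{G,U}$ is generated by one element, so any map from it to a coproduct factors through exactly one summand. We refer to the $e_{G,U}$ making up a global set as its \emph{components}.

\begin{example}
The global set $n_H\coloneqq e_{H,\Out(H)}$ sends $G$ to the set of normal subgroups $N\subset G$ with $G/N\cong H$.
\end{example}

\begin{lemma}\label{lemma:sets}
\leavevmode
\begin{enumerate}
\item Global sets are closed under finite limits, finite coproducts, and summands. The equalizer of any two maps $A\rightrightarrows B$ in $\cS$ is a summand of $A$. In particular, the diagonal $A\to A\times A$ is a summand inclusion.
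\item The linearization $\Q[A]$ of any global set belongs to $\cP$, and every object of $\cP$ is a retract of one of this form. In particular, $\cP$ is closed under tensor products.
\end{enumerate}
\end{lemma}

\begin{proof}
Closure under finite coproducts and summands is clear, and $e_1$ is terminal. Write $e_{G,U}=\Epi(-,G)/\tilde U$ for the preimage $\tilde U\subset\Aut(G)$ of $U$. We have
\[
\Epi(-,G)\times\Epi(-,G')=\coprod\nolimits_W\Epi(-,W),
\]
where $W$ runs through the subgroups of $G\times G'$ surjecting onto both factors. Thus $e_{G,U}\times e_{G',U'}$ is the coproduct, over the $(\tilde U\times\tilde U')$-orbits of such $W$, of the quotients of $\Epi(-,W)$ by the stabilizer of $W$. This stabilizer acts through a group of automorphisms of $W$ containing the inner ones, so the product is a global set.

As surjections are epimorphisms, all structure maps of a global set $B$ are injective. The complement of the equalizer of $A\rightrightarrows B$ is therefore again a subpresheaf, which completes the proof of (1).

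For (2) it suffices to note that averaging over $U$ exhibits $\Q[e_{G,U}]$ as a retract of the projective generator $\Q[e_G]$.
\end{proof}

We denote the map $\Q[A]\to\one$ induced by $A\to e_1$ by $\epsilon$.

\begin{remark}\label{rk:additive}
Any additive symmetric monoidal functor $\cP\to\cB$ into an additive symmetric monoidal category induces a tt-functor $\cK=K^b(\cP)\to K^b(\cB)$. All our exotic primes will come from functors of this form.
\end{remark}

\begin{construction}
Let $\Gamma$ be a \emph{pro-$\cU$ group}, i.e.\ a profinite group all of whose finite continuous quotients belong to $\cU$. For a presheaf $A$ of sets or vector spaces on $\Out_\cU$ we set
\[
A(\Gamma)\coloneqq\colim_NA(\Gamma/N),
\]
where $N$ runs through the open normal subgroups. As the colimit is filtered, this commutes with colimits, finite limits, and tensor products. We define the \emph{geometric fixed points} of $X\in\cK$ as $\Phi^\Gamma_*X\coloneqq H_*(X(\Gamma))$. For finite $\Gamma$ this is $\pi_*\Phi^\Gamma X$. By the K\"unneth theorem, the kernel $\fP_\Gamma$ of $\Phi^\Gamma_*$ is a prime ideal of $\cK$.
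\end{construction}

\subsection{Tensor triangular geometry}\label{subsec:tt}
Let $\cT$ be an essentially small tt-category. Its Balmer spectrum $\Spc(\cT)$ is the space of prime thick tensor ideals, and $\supp(X)$ is the closed set of primes not containing $X$. We will use the following facts, none of which requires $\cT$ to be rigid.
\begin{enumerate}
\item[(T1)] If a thick tensor ideal $J$ contains no tensor power of $X$, then it is contained in a prime that does not contain $X$ \cite[Lemma~2.2]{Bal05}.
\item[(T2)] The complement of $\supp(X)$ is quasi-compact and open, and it is the Balmer spectrum of the Verdier quotient $\cT/\langle X\rangle$ \cite[Propositions~2.14 and~3.11]{Bal05}.
\item[(T3)] The ring $\End(\one)$ is commutative and acts on $\cT$, with $g^2$ acting as zero on $\cone(g)$. The assignment $\fP\mapsto\{g:\cone(g)\notin\fP\}$ is a spectral map $\Spc(\cT)\to\Spec\End(\one)$ \cite[Section~2 and Corollary~5.6]{Bal10}.
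\end{enumerate}

\section{Homology theories with a K\"unneth isomorphism}\label{sec:kunneth}

\begin{definition}
A \emph{K\"unneth theory} over a field $k$ is a symmetric monoidal functor from $\cK$ to $\Z$-graded $k$-vector spaces that commutes with shifts and sends exact triangles to long exact sequences.
\end{definition}

Note that $k$ necessarily has characteristic zero. The goal of this section is to prove:

\begin{theorem}\label{thm:kunneth}
Let $F$ be a K\"unneth theory over an algebraically closed field $k$. Then there is a pro-$\cU$ group $\Gamma$ and a natural isomorphism $F\cong k\otimes_\Q\Phi^\Gamma_*$.
\end{theorem}

We begin with the corresponding statement for global sets.

\begin{definition}
A \emph{model} is a functor $M\colon\cS\to\mathrm{Set}$ preserving finite products and finite coproducts.
\end{definition}

A model preserves pullbacks along summand inclusions. Every equalizer is a pullback of a diagonal, so Lemma~\ref{lemma:sets} shows that models preserve all finite limits.

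\begin{lemma}\label{lemma:prorep}
Let $M$ be a model such that $M(e_G)\to M(e_{G,U})$ is surjective for all $G$ and $U$. Then there is a pro-$\cU$ group $\Gamma$ with $M(A)\cong A(\Gamma)$, naturally in $A\in\cS$.
\end{lemma}

\begin{proof}
Let $I$ be the category of pairs $(G,m)$ with $G\in\Out_\cU$ and $m\in M(e_G)$. By assumption, every element of any $M(A)$ is the image of some such $m$ under a map $e_G\to A$. Taking $A=e_1$ and $A=e_G\times e_{G'}$, we see that $I$ is non-empty and that any two objects receive maps from a third.

Next, suppose that two maps $e_G\rightrightarrows A$ agree on some $m\in M(e_G)$. Then their equalizer is a non-empty summand of $e_G$, so they are equal. It follows that $I$ is a cofiltered preorder and that the natural map $\colim_{(G,m)}A(G)\to M(A)$ is bijective.

Replace $I$ by an equivalent poset and write $G_i$ for the group at $i\in I$. It remains to choose for each $i\to j$ a surjection $\alpha_{ij}\colon G_i\to G_j$ in the given conjugacy class, compatibly with composition. We can then take $\Gamma=\lim_IG_i$.

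Each $\alpha_{ij}$ ranges over a finite set, so by compactness it is enough to make compatible choices on any finite subset $J\subset I$. Pick $h\in I$ mapping to all $j\in J$, together with representatives $\pi_j\colon G_h\to G_j$. For each $i\to j$ in $J$ there is then a unique representative with $\alpha_{ij}\pi_i=\pi_j$, and these are compatible by uniqueness.
\end{proof}

The passage from sets to vector spaces is provided by the following standard fact.

\begin{lemma}\label{lemma:coalgebra}
Let $C$ be a graded-cocommutative coalgebra over an algebraically closed field $k$, and assume that $C\otimes C=\Delta(C)\oplus C'$ as graded coalgebras. Then $C$ is concentrated in degree $0$, and its grouplike elements form a basis.
\end{lemma}

\begin{proof}
Let $e$ be the functional on $C\otimes C$ that agrees with the counit on $\Delta(C)$ and vanishes on $C'$. In the dual algebra, $e$ annihilates every functional vanishing on $\Delta(C)$, and in particular those of the form $x\otimes1-1\otimes x$.

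The coalgebra $C$ is the union of its finite-dimensional graded subcoalgebras. Let $R$ be the dual of one of them. Then $e$ restricts to an element $e\in R\otimes R$ of degree $0$ which multiplies to $1\in R$ and satisfies $(x\otimes1-1\otimes x)e=0$ for all $x\in R$.

As $R$ is finite-dimensional and graded-commutative, it is a product of local graded algebras with residue field $k$. Let $\chi\colon R\to k$ be the residue map of one of the factors and set $\bar e\coloneqq(\id\otimes\chi)(e)$. Then $\chi(\bar e)=1$, so $\bar e$ is a unit in this factor. On the other hand $x\bar e=0$ for all $x\in\ker\chi$, so the factor is $k$. Thus $R$ is a product of copies of $k$, and $C$ is spanned by grouplike elements of degree $0$. Grouplike elements are always linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kunneth}]
For every global set $A$, the diagonal makes $C_A\coloneqq F(\Q[A])$ into a graded-cocommutative coalgebra. This is functorial in $A$, with $C_{A\times B}=C_A\otimes C_B$ and $C_{A\amalg B}=C_A\oplus C_B$. By Lemmas~\ref{lemma:sets} and~\ref{lemma:coalgebra}, we have $C_A=k[M(A)]$ for the set $M(A)$ of grouplike elements, and $M$ is a model. Since $\Q[e_G]\to\Q[e_{G,U}]$ has a section, $M(e_G)\to M(e_{G,U})$ is surjective. Thus $M(A)\cong A(\Gamma)$ for some $\Gamma$ by Lemma~\ref{lemma:prorep}.

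Every map $\Q[e_G]\to\Q[e_{G'}]$ is a linear combination of maps of global sets, so the isomorphisms $F(\Q[e_G])\cong k[e_G(\Gamma)]$ are natural in all such maps. Passing to sums and retracts, we get a natural isomorphism $F(P)\cong k\otimes P(\Gamma)$ for $P\in\cP$. As this is concentrated in degree $0$, the usual comparison with cellular homology, applied to the filtration of a bounded complex $X$ by its brutal truncations, identifies $F(X)$ naturally with the homology of $k\otimes X(\Gamma)$.
\end{proof}

\section{Graphs as groups}\label{sec:graphs}

\begin{convention}
For the rest of the article we assume that $\cU$ contains a group that is not nilpotent.
\end{convention}

\begin{definition}
A \emph{graph} $\fg$ consists of a set $V$ of vertices, a set $E_k$ of \emph{edges of color $k$} for each integer $k\ge2$, and maps $s,t\colon E_k\to V$ with $s(e)\ne t(e)$ for every edge $e$. It is \emph{finite} if it has finitely many vertices and edges in total. An \emph{embedding} is a map of graphs that is injective on vertices and on edges.
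\end{definition}

In this section we will prove the following precise form of Theorem~\ref{intro:E}:

\begin{theorem}\label{thm:graphs}
There are global sets $\bV$ and $\bE_k$ for $k\ge2$, maps $s,t\colon\bE_k\to\bV$, and a contravariant functor $\fg\mapsto\Gamma_\fg$ from graphs and embeddings to pro-$\cU$ groups and surjections, such that
\[
\fg\cong\big(\bV(\Gamma_\fg),\bE_k(\Gamma_\fg),s,t\big)
\]
naturally in $\fg$. If $\fg$ is finite, then so is $\Gamma_\fg$.
\end{theorem}

The only consequence of our assumption on $\cU$ that we need is the following well-known one.

\begin{lemma}\label{lemma:schmidt}
There are distinct primes $p$ and $q$ such that $\cU$ contains the group $D=\F\rtimes\langle\zeta\rangle$, where $\zeta$ is a primitive $p$-th root of unity in characteristic $q$, acting by multiplication on $\F=\F_q[\zeta]$.
\end{lemma}

\begin{proof}
Let $G\in\cU$ be a non-nilpotent group of minimal order, so that all its proper subgroups and quotients are nilpotent. By Schmidt's theorem \cite[Satz~III.5.2]{Hup}, $G=Q\rtimes C$ for a $q$-group $Q$ and a cyclic $p$-group $C$ with $p\ne q$. The center of $G$ is trivial, as otherwise $G/Z(G)$ and hence $G$ would be nilpotent. The maximal subgroup $C'$ of $C$ centralizes $Q$ because $QC'$ is nilpotent, so it is central, and $C$ has order $p$.

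As the action of $C$ on $Q$ is coprime and non-trivial, it is non-trivial on the Frattini quotient of $Q$. By Maschke's theorem, it is then non-trivial on some simple quotient module of the latter. By minimality $Q$ is itself this simple module, i.e.\ $G\cong D$.
\end{proof}

We fix such $p$, $q$, and $\zeta$.

\begin{construction}
Let $\fg$ be a finite graph. We write $\Lambda_\fg$ for the $\F_p$-vector space with basis the vertices of $\fg$ together with symbols $u_{e,1},\dots,u_{e,k}$ for every edge $e$ of color $k$. The \emph{weights} of $\fg$ are the following family of vectors in $\Lambda_\fg$:
\begin{enumerate}
\item every vertex $v$, listed twice;
\item for every edge $e$ of color $k$, the vectors
\[
u_{e,i}\quad\text{and}\quad u_{e,i}+s(e)\quad(1\le i\le k),\qquad w_e\coloneqq t(e)+u_{e,1}+\dots+u_{e,k}.
\]
\end{enumerate}
Let $A_\fg\coloneqq\Hom(\Lambda_\fg,\F_p)$. For a weight $\lambda$, let $\F_\lambda$ be the simple $\F_q[A_\fg]$-module $\F$ on which $a$ acts by $\zeta^{a(\lambda)}$. We set
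\[
M_\fg\coloneqq\bigoplus\nolimits_\lambda\F_\lambda,\qquad\Gamma_\fg\coloneqq M_\fg\rtimes A_\fg.
\]
As the weights span $\Lambda_\fg$, the action of $A_\fg$ on $M_\fg$ is faithful and $\Gamma_\fg$ embeds into a power of $D$. Hence $\Gamma_\fg\in\cU$.

An embedding $\fh\to\fg$ identifies $\Lambda_\fh$ with a subspace of $\Lambda_\fg$ and the weights of $\fh$ with a subfamily of those of $\fg$. It therefore induces a surjection $\Gamma_\fg\to\Gamma_\fh$, and this is functorial. For an arbitrary graph $\fg$ we define $\Gamma_\fg$ as the limit of the groups $\Gamma_\fh$ over all finite subgraphs $\fh$.
\end{construction}

Write $\mathfrak v$ for the graph with one vertex, and $\mathfrak e_k$ for the graph with two vertices and a single edge, of color $k$. Embeddings of these into $\fg$ are the same as vertices and edges of color $k$, respectively. The main point is that $\Gamma_\fg$ has no unexpected quotients of the corresponding types:

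\begin{proposition}\label{prop:no-accidents}
Let $\fg$ be a finite graph and let $\fh$ be $\mathfrak v$ or $\mathfrak e_k$. For every surjective homomorphism $\pi\colon\Gamma_\fg\to\Gamma_\fh$ there is a unique embedding $\iota\colon\fh\to\fg$ such that the surjection induced by $\iota$ has the same kernel as $\pi$. Moreover, for every vertex $x$ of $\fh$, the composite of $\pi$ with the surjection $\Gamma_\fh\to\Gamma_{\mathfrak v}$ induced by $x$ has the same kernel as the surjection induced by $\iota(x)$.
\end{proposition}

\begin{proof}
Let us call the points of the projective space of $\Lambda_\fg$ spanned by the weights the \emph{points of $\fg$}, and count them with multiplicity. The vertices are double points, and all other points are simple. The point $[\lambda]$ is determined by the module $\F_\lambda$, as the kernel of the action is $\lambda^\perp$.

\textit{Step 1: Reduction to linear algebra.} The group $M_\fg$ is the unique Sylow $q$-subgroup of $\Gamma_\fg$. So $\pi$ induces a surjection $A_\fg\to A_\fh$, dual to an injection $\pi^*\colon\Lambda_\fh\to\Lambda_\fg$, and a surjection of $A_\fg$-modules $M_\fg\to M_\fh$. It follows that $\pi^*$ sends each point of $\fh$ to a point of $\fg$ of at least the same multiplicity.

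Suppose that $\pi^*$ preserves all multiplicities. Then $L\coloneqq M_\fg\cap\ker\pi$ is the sum of those $\F_\lambda$ for which $[\lambda]$ is not the image of a point of $\fh$. Moreover, $\pi(A_\fg)$ is a Sylow $p$-subgroup of $\Gamma_\fh$, so it meets $M_\fh$ trivially and acts faithfully on it. Thus $\ker\pi$ is the product of $L$ with the kernel of the action of $A_\fg$ on $M_\fg/L$. In this case $\ker\pi$ and the image of the set of points of $\fh$ therefore determine each other.

For $\fh=\mathfrak v$ the proposition follows, as the only double points of $\fg$ are its vertices. For $\fh=\mathfrak e_k$ it remains to show that $\pi^*$ maps the points of $\fh$ onto the points belonging to a single edge $e$ of color $k$ and its two endpoints, sending source to source and target to target.

\textit{Step 2: The case of an edge.} Write $x,y,u_1,\dots,u_k\in\Lambda_\fg$ for the images under $\pi^*$ of the source, the target, and the remaining basis vectors of $\Lambda_\fh$. Then $[x]$ and $[y]$ are distinct vertices of $\fg$. Let $\Lambda_0\subset\Lambda_\fg$ be the span of all vertices.

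For each $i$, the three distinct points $[x]$, $[u_i]$, and $[u_i+x]$ of $\fg$ are collinear. The only points of $\fg$ in $\Lambda_0$ are the vertices, and no three of these are collinear. So $[u_i]$ and $[u_i+x]$ lie outside $\Lambda_0$, and they agree modulo $\Lambda_0$. Inspecting the list of weights, we get
\[
\{[u_i],[u_i+x]\}=\{[u_{e_i,j_i}],[u_{e_i,j_i}+s(e_i)]\}\qquad\text{and}\qquad[x]=[s(e_i)]
\]
for some edge $e_i$ and some index $j_i$. The $k$ pairs $(e_i,j_i)$ are distinct because $\pi^*$ is injective.

Now consider the point $[y+u_1+\dots+u_k]$ of $\fg$. Apart from vertices, it involves exactly the $k\ge2$ basis vectors $u_{e_i,j_i}$. It must therefore be $[w_e]$ for an edge $e$ of color $k$, and $e_i=e$ for all $i$. Finally, the $\Lambda_0$-component of $y+u_1+\dots+u_k$ is $y$ plus a multiple of $x$, and it is proportional to $t(e)$. Since $[x]$ and $[y]$ are distinct vertices, this forces $[y]=[t(e)]$.
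\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We set $\bV\coloneqq n_{\Gamma_{\mathfrak v}}$ and $\bE_k\coloneqq n_{\Gamma_{\mathfrak e_k}}$. The only embedding of $\mathfrak e_k$ into itself is the identity. Applying the proposition to automorphisms of $\Gamma_{\mathfrak e_k}$, we see that the kernels of the two surjections $\Gamma_{\mathfrak e_k}\to\Gamma_{\mathfrak v}$ given by the source and the target are characteristic subgroups. These surjections therefore induce well-defined maps $s,t\colon\bE_k\to\bV$.

Sending an embedding to the kernel of the induced surjection now defines a natural map of graphs from $\fg$ to $(\bV(\Gamma_\fg),\bE_k(\Gamma_\fg),s,t)$. For finite $\fg$ this is an isomorphism by the proposition, and the general case follows by passing to the colimit over all finite subgraphs.
\end{proof}

\section{The analytic story}\label{sec:analytic}

In this section we construct the counterexamples to the nilpotence and thick subcategory theorems. We start with the rational statement:

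\begin{theorem}\label{thm:rational}
There is a map $f\colon W\to Y$ in $\cK$ with the following properties:
\begin{enumerate}
\item Every K\"unneth theory $F$ satisfies $F(f)=0$ and $F(\cone f)\ne0$.
\item There is a tt-functor $\Psi$ from $\cK$ to a non-zero tt-category such that $\Psi(f)$ is an isomorphism and $\Psi(Y)\cong\one$.
\end{enumerate}
In particular, $f^{\otimes n}\ne0$ for all $n$, and $\langle\cone f\rangle\ne\cK$.
\end{theorem}

\subsection{A map invisible to all groups}

\begin{construction}\label{constr:f}
Set $\bE\coloneqq\bE_2$ and $\bB\coloneqq\bE_3$, and write $b\colon\bB\to\bV$ for the source map. We think of $\bE$ as the set of actual edges, and we only use $\bB$ to mark some vertices as \emph{roots}. Consider the map $j\coloneqq(t,b)\colon\bE\amalg\bB\to\bV$, and let $\bC$ be the complement of the diagonal in $(\bE\amalg\bB)\times_\bV(\bE\amalg\bB)$. This is a global set by Lemma~\ref{lemma:sets}. We define complexes
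\[
W\coloneqq\Big(\Q[\bE]\oplus\Q[\bB]\xrightarrow{\;d=(t-2s,\;b)\;}\Q[\bV]\Big),\qquad Y\coloneqq\Big(\Q[\bC]\xrightarrow{\;\epsilon\;}\one\Big),
\]
with $W$ in degrees $0$ and $-1$, and $Y$ in degrees $1$ and $0$. We let $f$ be the composite
\[
W\xrightarrow{\;a\;}\one\xrightarrow{\;c\;}Y,
\]
where $a$ is given by $(0,\epsilon)$ in degree $0$ and $c$ is the inclusion.
\end{construction}

\begin{lemma}\label{lemma:dichotomy}
For every pro-$\cU$ group $\Gamma$ one of the following holds:
\begin{enumerate}
\item The set $\bC(\Gamma)$ has at least two elements.
\item The set $\bC(\Gamma)$ is empty, and there is a function $\phi\colon\bV(\Gamma)\to\Z$ whose linear extension satisfies $\phi\circ d=(0,\epsilon)$.
\end{enumerate}
In either case, $\Phi^\Gamma_*f=0$ and $\Phi^\Gamma_*Y\ne0$.
\end{lemma}

\begin{proof}
Swapping the factors is a free involution of $\bC(\Gamma)$. So if (1) fails, then $\bC(\Gamma)$ is empty, i.e.\ $j$ is injective at $\Gamma$. Every vertex is then the target of at most one edge in $\bE(\Gamma)$, and no root is such a target. Consequently, every vertex $v$ is the endpoint of at most one directed path in $\bE(\Gamma)$ starting at a root. We set $\phi(v)=2^n$ if there is such a path and it has length $n$, and we set $\phi(v)=0$ if there is none. Then $\phi$ takes the value $1$ on all roots, and $\phi(t(e))=2\phi(s(e))$ for all $e\in\bE(\Gamma)$. This proves (2).

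In the first case $c(\Gamma)$ is nullhomotopic and $\Phi_1^\Gamma Y\ne0$. In the second case $\phi$ is a nullhomotopy of $a(\Gamma)$ and $\Phi_0^\Gamma Y=\Q$.
\end{proof}

\subsection{Completed geometric fixed points}
The function $\phi$ is in general unbounded. We will now exploit this by passing to a version of geometric fixed points that only allows bounded homotopies.

\begin{construction}
Let $\cB_0$ be the category whose objects are sets and whose morphisms $I\to J$ are the bounded operators $\ell^1(I)\to\ell^1(J)$ of real Banach spaces. Equivalently, these are the real $J\times I$ matrices whose columns have uniformly bounded $\ell^1$-norms. This is an additive category. It is symmetric monoidal via the cartesian product of sets and the Kronecker product of matrices. We write $\cB$ for its idempotent completion.

Fix a pro-$\cU$ group $\Gamma$, and let $g\colon\Q[A]\to\Q[A']$ be any map in $\cP$ between linearized global sets. The presheaf $A$ is generated by finitely many elements $x_i\in A(G_i)$. Every column of the matrix of $g(\Gamma)$ is thus the image of one of the vectors $g(x_i)\in\Q[A'(G_i)]$ under a map induced by a function $A'(G_i)\to A'(\Gamma)$. Hence the columns have uniformly bounded $\ell^1$-norms, and $g(\Gamma)$ extends to a bounded operator $\ell^1(A(\Gamma))\to\ell^1(A'(\Gamma))$.

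In this way we obtain an additive symmetric monoidal functor $\Q[A]\mapsto\ell^1(A(\Gamma))$. By Lemma~\ref{lemma:sets} it extends to $\cP\to\cB$, and we write
\[
\Psi^\Gamma\colon\cK\to K^b(\cB)
\]
for the tt-functor provided by Remark~\ref{rk:additive}.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $f$ be as in Construction~\ref{constr:f}. For (1) we may extend scalars to an algebraically closed field. By Theorem~\ref{thm:kunneth} and Lemma~\ref{lemma:dichotomy} we then have $F(f)=0$, so that $F(\cone f)$ contains $F(Y)\ne0$.

For (2), let $\fg$ be the graph with vertex set $\mathbb N=\{0,1,\dots\}$, one edge $n\to n+1$ of color $2$ for each $n$, and a single edge $0\to1$ of color $3$. We take $\Psi\coloneqq\Psi^{\Gamma_\fg}$. By Theorem~\ref{thm:graphs} the set $\bC(\Gamma_\fg)$ is empty, so $\Psi(c)$ is an isomorphism. Moreover, $\Psi(W)$ is a complex
\[
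\ell^1(\mathbb N)\oplus\mathbb R\longrightarrow\ell^1(\mathbb N)
\]
whose differential restricts to $T-2$ on the first summand, where $T$ is the shift operator. The map $\Psi(a)$ is the projection to $\mathbb R$. As $T$ has norm $1$, the operator $T-2$ has the bounded inverse $-\sum_{n\ge0}2^{-n-1}T^n$. Thus $\Psi(a)$ is a degreewise split surjection with contractible kernel, hence a homotopy equivalence.

The final claims follow since $\Psi(f^{\otimes n})$ is an isomorphism of non-zero objects, while $\cone f$ lies in the proper ideal $\ker\Psi$.
\end{proof}

\begin{remark}
By (T1) there are primes containing $\ker\Psi$, and by the theorem none of them is the kernel of a K\"unneth theory. They are not pulled back from any rigid tt-category either. Indeed, $\Psi$ inverts the linearizations of $s\colon\bE\to\bV$, of $j$, and of $\bB\to e_1$, so that $\Q[\bE]\cong\Q[\bE]\oplus\one$ modulo $\ker\Psi$. Taking dimensions shows that this cannot happen in a non-zero rigid tt-category.
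\end{remark}

\subsection{Integral lifts}
We can now prove Theorem~\ref{intro:A}.

\begin{theorem}\label{thm:integral}
There are a map $\tilde f$ of compact global spectra and a compact global spectrum $\tilde X$ such that
\[
K_*\Phi^G\tilde f=0\qquad\text{and}\qquad K_*\Phi^G\tilde X\ne0
\]
for all $G\in\cU$ and all Morava $K$-theories $K$, and such that $\tilde f_\Q\cong f\oplus\Sigma f$ and $\tilde X_\Q\cong\cone f\oplus\Sigma\cone f$. In particular, no smash power of $\tilde f$ is rationally null, and $\langle\tilde X_\Q\rangle\ne\cK$.
\end{theorem}

\begin{proof}
Recall that $\Phi^G\Sigma^\infty_+B_{\mathrm{gl}}H\simeq\Sigma^\infty_+\Map(BG,BH)$. The components of this mapping space are classifying spaces of subgroups of $H$, and they are indexed by the set $\Rep(G,H)$ of conjugacy classes of homomorphisms. Thus the rationalization of $\Sigma^\infty_+B_{\mathrm{gl}}H$ is $\Q[\Rep(-,H)]$. Moreover, after inverting a multiple $m$ of $|H|$, its geometric fixed points at $G$ become a sum of copies of $\mathbb S[1/m]$ indexed by $\Rep(G,H)$. The module $\Q[e_{H,U}]$ is the image of the idempotent of $\Q[\Rep(-,H)]$ that discards non-surjective homomorphisms and then averages over $U$.

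For compact global spectra, inverting integers commutes with forming groups of morphisms. We can therefore find an integer $m>1$, divisible by the orders of all $H$ and $U$ occurring in the components of $\bV,\bE,\bB,\bC$, such that the corresponding idempotents lift to idempotents of $\mathbb S[1/m]$-linear global spectra. Splitting them gives compact $\mathbb S[1/m]$-linear global spectra $A'$ with rationalization $\Q[A]$ for $A\in\{\bV,\bE,\bB,\bC\}$. After enlarging $m$, the maps $s,t,b,\epsilon$ used in Construction~\ref{constr:f} lift as well.

By construction, $\Phi^GA'$ is a sum of copies of $\mathbb S[1/m]$ indexed by $A(G)$. Maps between such sums are determined by their rationalizations, so on $\Phi^G$ our lifts induce the maps given by the functions of the same name.

Let $W'$ be the fiber of $d\colon\bE'\oplus\bB'\to\bV'$, let $Y'$ be the cofiber of $\epsilon\colon\bC'\to\mathbb S[1/m]$, and define $f'\colon W'\to\mathbb S[1/m]\to Y'$ as before. We now apply Lemma~\ref{lemma:dichotomy} to $G$. In the first case, $\Phi^G\bC'\to\mathbb S[1/m]$ has a section. In the second case, the integer-valued function $\phi$ factors $\Phi^G(0,\epsilon)$ through $\Phi^Gd$. In both cases we conclude that $\Phi^Gf'$ is null and that $\Phi^GY'$ is a non-empty sum of shifts of $\mathbb S[1/m]$.

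By Neeman's localization theorem \cite[Theorem~2.1]{Nee}, there are compact global spectra $\tilde W$ and $\tilde Y$ that become $W'\oplus\Sigma W'$ and $Y'\oplus\Sigma Y'$ after inverting $m$. Choose a map $\tilde f\colon\tilde W\to\tilde Y$ that is divisible by $m$ and becomes $m^i(f'\oplus\Sigma f')$ for some $i$, and set $\tilde X\coloneqq\cone(\tilde f)\oplus\mathbb S/m$. These have the required rationalizations.

If $m$ is zero in $K_*$, then $K_*\Phi^G\tilde f=0$ by divisibility, and $K_*(\mathbb S/m)\ne0$. Otherwise $m$ is invertible in $K_*$. Then $K_*\Phi^G\tilde f=0$ because $\Phi^Gf'$ is null, and so $K_*\Phi^G\tilde X$ contains $K_*\Phi^GY'\ne0$.
\end{proof}

\begin{remark}\label{rk:lie}
Let $\cU$ consist of all finite groups. The forgetful functor from global spectra for all compact Lie groups to $\cU$-global spectra is symmetric monoidal and preserves sums. It has a fully faithful left adjoint $L$, which preserves compact objects and satisfies $\Phi^GL\simeq\Phi^{\pi_0G}$, see \cite[Theorem~4.5.1 and Proposition~4.5.8]{Sch18}. Thus $L\tilde f$ and $L\tilde X$ are counterexamples for the family of all compact Lie groups. To see that $\langle L\tilde X\rangle$ is proper, note that otherwise the sphere would lie in the localizing ideal generated by $\tilde X$, and hence in $\langle\tilde X\rangle$ by \cite[Theorem~2.1]{Nee}.
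\end{remark}

\section{The Diophantine story}\label{sec:diophantine}

We fix $r\ge1$ and write $R\coloneqq\Q[n_1,\dots,n_r]$, so that $\mathbb A^r_\Q=\Spec R$. As the main result of this section we will prove:

\begin{theorem}\label{thm:murphy}
There are an object $X_r\in\cK$ and a ring homomorphism $R\to\End(\one)$ into the endomorphisms of the unit of $\cK_r\coloneqq\cK/\langle X_r\rangle$ such that the induced spectral map
\[
\rho\colon U_r\coloneqq\Spc(\cK)\setminus\supp(X_r)=\Spc(\cK_r)\longrightarrow\Spec R
\]
has the following properties:
\begin{enumerate}
\item If $\Gamma$ is a pro-$\cU$ group with $\fP_\Gamma\in U_r$, then $\rho(\fP_\Gamma)\in\Z^r$. Every point of $\Z^r$ arises in this way from a finite group.
\item The map $\rho$ is surjective.
\end{enumerate}
\end{theorem}

\subsection{Lengths of paths as endomorphisms of the unit}

\begin{construction}\label{constr:tau}
Set $\bE\coloneqq\bE_2$ and $\bB_i\coloneqq\bE_{i+3}$ for $0\le i\le r$, and write $b_i\colon\bB_i\to\bV$ for the source maps. We let $X_r$ be the direct sum of the complexes
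\[
\Q[\bE]\xrightarrow{\;t-s\;}\Q[\bV]\xrightarrow{\;\epsilon\;}\one\qquad\text{and}\qquad\Q[\bB_i]\xrightarrow{\;\epsilon\;}\one\quad(0\le i\le r).
\]
In $\cK_r$ we get maps $\beta_i\coloneqq b_i\epsilon^{-1}\colon\one\to\Q[\bV]$, each of which is a section of $\epsilon$. The first complex becomes an exact triangle in $\cK_r$, which is split by $\beta_0$. So there are unique maps $\gamma_i\colon\one\to\Q[\bE]$ with
\[
(t-s)\gamma_i=\beta_i-\beta_0.
\]
We define $\tau_i\coloneqq\epsilon\gamma_i\in\End(\one)$, and we let $R\to\End(\one)$ be given by $n_i\mapsto\tau_i$. Via (T2) and (T3) this determines $\rho$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:murphy}(1)]
We have $\Phi_*^\Gamma X_r=0$ if and only if the graph with vertices $\bV(\Gamma)$ and edges $\bE(\Gamma)$ is a tree and each $\bB_i(\Gamma)$ has exactly one element, marking a vertex $v_i$. In this case $\Phi_*^\Gamma\gamma_i$ is the $1$-chain given by the path from $v_0$ to $v_i$. Thus $\Phi_*^\Gamma\tau_i$ is an integer $a_i$, namely the number of forward edges minus the number of backward edges of this path. For $g\in R$, the object $\cone g(\tau)$ survives $\Phi_*^\Gamma$ if and only if $g(a_1,\dots,a_r)=0$. In other words, $\rho(\fP_\Gamma)=(a_1,\dots,a_r)$.

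Every integer point is obtained by marking vertices on a sufficiently long finite directed path, and hence from a finite group by Theorem~\ref{thm:graphs}.
\end{proof}

\subsection{Paths of formal length}
To hit the remaining points of $\Spec R$ we need a version of geometric fixed points in which the marked vertices sit at indeterminate positions:

\begin{proposition}\label{prop:interpolation}
There are an additive symmetric monoidal category $\mathcal M$ with $\End(\one)=R$ and a tt-functor $\Theta\colon\cK_r\to K^b(\mathcal M)$ with $\Theta(\tau_i)=n_i$.
\end{proposition}

Write $\cN$ for the set of $n\in\Z^r$ with $0<n_1<\dots<n_r$, and put $n_0\coloneqq0$. We say that a statement holds \emph{eventually} if it holds whenever all the gaps $n_i-n_{i-1}$ are sufficiently large.

\begin{definition}
A subset of $\cN\times\Z^m$ is \emph{definable} if it is a finite Boolean combination of conditions $z-z'\le c$, where $c\in\Z$ and $z,z'$ are among $n_0,\dots,n_r$ and the coordinates $x_1,\dots,x_m$ of $\Z^m$. A function $\cN\times\Z^m\to\Q$ is \emph{piecewise polynomial} if it is a finite sum of products of a polynomial in $(n,x)$ with the indicator function of a definable set.
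\end{definition}

\begin{lemma}\label{lemma:sum}
If $g$ is a piecewise polynomial function on $\cN\times\Z^m$ with $m\ge1$, then $\sum_{x_m=0}^{n_r+1}g$ is a piecewise polynomial function on $\cN\times\Z^{m-1}$. A piecewise polynomial function on $\cN$ eventually agrees with a unique polynomial.
\end{lemma}

\begin{proof}
By inclusion and exclusion we may assume that $g$ is the product of a polynomial $h$ with the indicator function of a conjunction of conditions $z-z'\le c$. Together with the range of summation, the conditions depending on $x_m$ amount to finitely many lower and upper bounds on $x_m$. Each bound is of the form $z+c$ for one of the other variables $z$.

Partition $\cN\times\Z^{m-1}$ into finitely many definable sets on each of which the largest lower bound $\alpha$ and the smallest upper bound $\beta$ are given by fixed such expressions, and on which either $\alpha\le\beta$ or $\alpha>\beta$ throughout. In the second case the sum is empty. In the first case $\sum_{x_m=\alpha}^\beta h=H|_{x_m=\beta+1}-H|_{x_m=\alpha}$, where $H$ is a polynomial whose forward difference in $x_m$ is $h$. This proves the first statement.

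For the second one, note that every condition $n_i-n_j\le c$ is either eventually true or eventually false, and that a polynomial which eventually vanishes is zero.
\end{proof}

\begin{construction}
We define a $\Q$-linear category $\cA$. Its objects are the definable sets $Z\subset\cN\times\Z^m$, for any $m\ge0$, on which $0\le x_j\le n_r+1$ for all $j$. We view such a $Z$ as a family of finite sets $Z_n$ indexed by $n\in\cN$. A morphism $Z\to Z'$ is a family of matrices $\Q[Z_n]\to\Q[Z'_n]$ whose entries, extended by zero, form a piecewise polynomial function. We identify two families if they eventually agree.

By Lemma~\ref{lemma:sum}, matrix multiplication defines a composition. The cartesian product of sets and the Kronecker product of matrices make $\cA$ symmetric monoidal, and $\End(\one)=R$ by the same lemma. We let $\mathcal M$ be the category of $\Q$-linear presheaves on $\cA$ with the Day convolution product. It contains $\cA$ as a full symmetric monoidal subcategory.
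\end{construction}

\begin{proof}[Proof of Proposition~\ref{prop:interpolation}]
For $n\in\cN$ let $\fg_n$ be the graph with vertices $0,\dots,n_r+1$, an edge $x\to x+1$ of color $2$ for every $0\le x\le n_r$, and an edge $n_i\to n_i+1$ of color $i+3$ for every $0\le i\le r$. We cannot directly evaluate global sets at the groups $\Gamma_{\fg_n}$, since their cardinalities may grow exponentially in $n$. Instead we will pass through functors on graphs.

Let $\cC$ be the category of finite graphs and embeddings. Let $\Mod(\cC)$ be the category of covariant functors from $\cC$ to $\Q$-vector spaces, with the pointwise tensor product. Restriction along $\fg\mapsto\Gamma_\fg$ is an additive symmetric monoidal functor
\begin{equation}\label{eq:restriction}
\cP\to\Mod(\cC).
\end{equation}
By Theorem~\ref{thm:graphs}, it sends $\Q[\bV]$ and $\Q[\bE_k]$ to $P_{\mathfrak v}$ and $P_{\mathfrak e_k}$, where $P_\fh\coloneqq\Q[\Emb(\fh,-)]$.

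Let $\cQ\subset\Mod(\cC)$ be the full symmetric monoidal subcategory on the tensor products $P_{\fh_1}\otimes\dots\otimes P_{\fh_l}$. Factoring a tuple of embeddings through the union of their images gives a finite decomposition
\begin{equation}\label{eq:amalgams}
\Emb(\fh_1,-)\times\dots\times\Emb(\fh_l,-)\cong\coprod\Emb(\fh,-),
\end{equation}
indexed by the isomorphism classes of jointly surjective families of embeddings $\fh_j\to\fh$. Thus $\cQ$ consists of finitely generated projective objects, and it generates $\Mod(\cC)$.

We now define a $\Q$-linear symmetric monoidal functor $\cQ\to\cA$ by evaluation at the graphs $\fg_n$. As $\fg_n$ has no parallel edges of the same color, an embedding into it is determined by the images of the vertices. Using these images as coordinates, $\prod_j\Emb(\fh_j,\fg_n)$ becomes an object of $\cA$. The pieces of the decomposition \eqref{eq:amalgams} are definable, being given by prescribing which coordinates agree. By the Yoneda lemma, any map in $\cQ$ is given on each piece by a fixed linear combination of restrictions along embeddings, and these merely select some of the coordinates. Its matrix is therefore piecewise polynomial, as required. The resulting functor is symmetric monoidal because evaluation at each $\fg_n$ is.

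By the universal property of Day convolution \cite{IK}, the inclusion of $\cQ$ extends to a cocontinuous symmetric monoidal functor from $\Q$-linear presheaves on $\cQ$ to $\Mod(\cC)$. This is an equivalence since $\cQ$ is a generating set of finitely generated projectives. By the same universal property, $\cQ\to\cA$ therefore extends to a cocontinuous symmetric monoidal functor $\Mod(\cC)\to\mathcal M$. Composing with \eqref{eq:restriction} and applying Remark~\ref{rk:additive}, we obtain a tt-functor $\Theta\colon\cK\to K^b(\mathcal M)$. It sends $\Q[\bV]$ and $\Q[\bE_k]$ to the objects of $\cA$ given by the vertices of $\fg_n$ and by its edges of color $k$.

Each $\fg_n$ has exactly one edge of color $i+3$, so $\Theta$ inverts $\epsilon\colon\Q[\bB_i]\to\one$. The first complex in Construction~\ref{constr:tau} is sent to the augmented chain complex of the path $0\to\dots\to n_r+1$. This has the contraction
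\[
1\mapsto[0],\qquad[x]\mapsto\sum\nolimits_{0\le y<x}[y\to y+1],
\]
whose matrices are indicator functions of definable sets. So $\Theta(X_r)=0$, and $\Theta$ descends to $\cK_r$. Finally, $\Theta(\gamma_i)=\sum_{0\le y<n_i}[y\to y+1]$ by uniqueness, whence $\Theta(\tau_i)=n_i$.
\end{proof}

\subsection{Varieties in the Balmer spectrum}
For $g_1,\dots,g_m\in R$ we write
\[
\mathrm{Kos}(g_1,\dots,g_m)\coloneqq\cone g_1(\tau)\otimes\dots\otimes\cone g_m(\tau)\in\cK_r.
\]
By the definition of $\rho$, the support of this object is the preimage of the common zero locus of the $g_j$.

\begin{proof}[Proof of Theorem~\ref{thm:murphy}(2)]
Let $\fp=(g_1,\dots,g_m)$ be a prime of $R$, and set $Z\coloneqq\mathrm{Kos}(g_1,\dots,g_m)$. The objects of $\cK_r$ on which some $h\in R\setminus\fp$ acts as zero form a thick tensor ideal $J$. By (T3), it contains $\cone h(\tau)$ for all $h\notin\fp$.

On the other hand, $J$ contains no tensor power of $Z$. Indeed, the complexes of finite sums of copies of $\one$ form a full subcategory of $K^b(\mathcal M)$, equivalent to the homotopy category of bounded complexes of finite free $R$-modules. For $l\ge1$, the object $\Theta(Z^{\otimes l})$ corresponds to a Koszul complex with zeroth homology $R/\fp$, and no $h\notin\fp$ acts as zero on this.

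By (T1) there is a prime $\fP\supset J$ of $\cK_r$ with $Z\notin\fP$. Then $\rho(\fP)$ contains all $g_j$ and no $h\notin\fp$, so $\rho(\fP)=\fp$.
\end{proof}

\begin{corollary}\label{cor:murphy}
For every closed subset $Z\subset\mathbb A^r_\Q$ choose equations $g_1,\dots,g_m$, and let $Y_Z\in\cK$ be the sum of $X_r$ and an object representing $\mathrm{Kos}(g_1,\dots,g_m)$. Then:
\begin{enumerate}
\item $Y_Z\in\langle Y_{Z'}\rangle$ if and only if $Z\subset Z'$.
\item $\Phi_*^GY_{Z'}=0$ implies $\Phi_*^GY_Z=0$ for all $G\in\cU$ if and only if $Z\cap\Z^r\subset Z'\cap\Z^r$. The same holds with pro-$\cU$ groups in place of finite ones.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\supp(Y_Z)=\supp(X_r)\cup\rho^{-1}(Z)$. Thus (2) and the `only if' part of (1) follow from Theorem~\ref{thm:murphy}.

Conversely, let $Z\subset Z'$, and let $g$ and $g'$ be the chosen tuples of equations. For large $l$, each $(g'_j)^l$ lies in the ideal $(g_1^2,\dots,g_m^2)$, so it acts as zero on $\mathrm{Kos}(g)$ by (T3). Hence $\mathrm{Kos}(g)$ is a retract of its tensor product with the cones of all $(g'_j)^l$. As the cone of $(g'_j)^l$ is an iterated extension of copies of the cone of $g'_j$, we conclude that $\mathrm{Kos}(g)\in\langle\mathrm{Kos}(g')\rangle$ in $\cK_r$. This means that $Y_Z\in\langle Y_{Z'}\rangle$.
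\end{proof}

\begin{example}
The closed points $n_1=\frac12$ and $n_1^2=-1$ of $\mathbb A^1_\Q$ give two compact rational global spectra whose geometric fixed points vanish at exactly the same finite and profinite groups, while neither lies in the ideal generated by the other.
\end{example}

\begin{remark}
Even the part of $\Spc(\cK)$ that can be approximated by finite groups is governed by number theory. The map $\rho$ is continuous for the constructible topologies, which are compact Hausdorff. So it sends the constructible closure of $\{\fP_G:G\in\cU\}\cap U_r$ onto that of $\Z^r$. The latter consists of the generic points of those subvarieties whose integer points are Zariski dense.
\end{remark}

\section{Undecidability}\label{sec:undecidable}

A global set is specified by a finite list of pairs $(G,U)$, and a map between linearized global sets is specified by the images of finitely many generators. A bounded complex of linearized global sets is therefore described by a finite amount of data, and we take such complexes as the inputs of our algorithms. The proof of Lemma~\ref{lemma:sets} shows that finite limits of global sets and tensor products of such complexes can be computed effectively.

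\begin{theorem}\label{thm:undecidable}
Neither of the following problems is decidable:
\begin{enumerate}
\item Given $X$, decide whether $\langle X\rangle=\cK$.
\item Given $X$ and $Y$, decide whether $\Phi_*^GX=0$ implies $\Phi_*^GY=0$ for all $G\in\cU$.
\end{enumerate}
\end{theorem}

So far we have only shown that certain ideals are proper. For the first part of the theorem we also need a way to prove that an ideal is all of $\cK$. This is provided by the following variant of the completeness theorems of G\"odel and Deligne.

\begin{proposition}\label{prop:completeness}
Let $J$ be a proper thick tensor ideal of $\cK$, and let $\cW$ be the class of maps of global sets whose linearization is invertible in $\cK/J$. Then there is a model $M\colon\cS\to\mathrm{Set}$ sending all maps in $\cW$ to bijections.
\end{proposition}

\begin{proof}
The class $\cW$ satisfies $2$-out-of-$3$, and it is closed under finite coproducts, finite products, and summands. It is also closed under base change: the pullback of $w\colon A\to B$ along $g\colon B'\to B$ is the summand of $w\times B'$ lying over the graph of $g$.

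Let $I\subset\cS$ be the full subcategory of those $B$ such that $B\to e_1$ belongs to $\cW$ and no component of $B$ has its linearization in $J$. As $J$ is proper, the objects of $I$ are non-empty. If $B\to e_1$ is any map in $\cW$, then discarding the components with linearization in $J$ yields an object $B^\flat\in I$. In particular $e_1\in I$, and any $B,B'\in I$ receive maps from $(B\times B')^\flat$.

Moreover, any two maps $B\rightrightarrows B'$ in $I$ agree. Indeed, their equalizer is a base change of the diagonal of $B'$, so its inclusion into $B$ belongs to $\cW$. The complementary summand then has its linearization in $J$, so it is empty. Thus $I$ is a cofiltered preorder.

A cofiltered limit of non-empty finite sets is non-empty, so we can choose a component $C_B\subset B$ for every $B\in I$, compatibly with all maps in $I$. We define
\[
M(A)\coloneqq\colim_{B\in I^{\mathrm{op}}}\Hom(C_B,A).
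\]
This preserves finite products since the colimit is filtered. It preserves finite coproducts since each $C_B$ is generated by one element.

Now let $w\colon A\to A'$ belong to $\cW$, and consider an element of $M(A')$ represented by $C_B\to A'$. The map
\[
B'\coloneqq(B\setminus C_B)\amalg(C_B\times_{A'}A)\longrightarrow B
\]
belongs to $\cW$, so $(B')^\flat\in I$. Its chosen component maps to $C_B$, hence lies in $C_B\times_{A'}A$, and so it provides a preimage in $M(A)$. Thus $M(w)$ is surjective. Applying this to the diagonal $A\to A\times_{A'}A$, which again belongs to $\cW$, shows that $M(w)$ is also injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
For (1), we use the theorem of Novikov and Boone \cite[Chapter~12]{Rot} to fix a finitely presented group $\pi=\langle g_1,\dots,g_m\mid r_1,\dots,r_l\rangle$ with undecidable word problem. We may assume that no $g_i$ is trivial in $\pi$.

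We think of the edges of color $i+2$ as labelled by $g_i$. For a word $w$ in the $g_i^{\pm1}$, let $\bP_w$ be the global set of paths spelling $w$. This is the iterated fiber product over $\bV$ of the corresponding $\bE_{i+2}$, with the roles of $s$ and $t$ exchanged for inverse letters. It comes with two endpoint maps $s,t\colon\bP_w\to\bV$, and we decompose $\bP_w=\bP_w^=\amalg\bP_w^{\ne}$ into their equalizer and its complement. Let $X_w$ be the sum of the cones of the linearizations of the maps
\begin{gather*}
s,t\colon\bE_{i+2}\to\bV\quad(1\le i\le m),\qquad\emptyset\to\bP_{r_j}^{\ne}\quad(1\le j\le l),\\
\bE_2\to e_1,\qquad\emptyset\to\bE_2\times_\bV\bP_w^=,
\end{gather*}
where the fiber product is formed along the two source maps. The complex $X_w$ can be computed from $w$. It is thus enough to show that $\langle X_w\rangle\ne\cK$ if and only if $w\ne1$ in $\pi$.

If $\langle X_w\rangle\ne\cK$, then Proposition~\ref{prop:completeness} provides a model $M$ inverting all of the above maps. As $M$ preserves finite limits and coproducts, the first line says that the permutations $ts^{-1}$ define a right action of $\pi$ on $M(\bV)$. The second line provides an element of $M(\bV)$ that is not fixed by $w$. Hence $w\ne1$.

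Conversely, assume $w\ne1$. Let $\fg$ be the Cayley graph of $\pi$, with edges $x\to xg_i$ of color $i+2$, together with a single edge of color $2$ between any two distinct vertices. By Theorem~\ref{thm:graphs} all of the above maps become bijections at $\Gamma_\fg$. So $X_w$ belongs to the prime $\fP_{\Gamma_\fg}$, which completes the proof of (1).

For (2), we use the negative solution of Hilbert's tenth problem \cite{Mat}: for a suitable fixed $r$, it is undecidable whether a polynomial $g\in\Z[n_1,\dots,n_r]$ has an integer root. Represent each $\tau_i$, once and for all, by a fraction
\[
\one\xleftarrow{\;\sigma_i\;}T_i\xrightarrow{\;\tau_i'\;}\one
\]
in $\cK$ with $\sigma_i$ invertible in $\cK_r$. If $g$ has degree at most $e$ in each variable, then $g(\tau)$ is represented by the fraction with apex $\bigotimes_iT_i^{\otimes e}$, denominator $\bigotimes_i\sigma_i^{\otimes e}$, and numerator obtained by homogenizing $g$. The cone $C_g$ of this numerator represents $\mathrm{Kos}(g)$.

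The terms of $T_i$ may only be retracts of linearized global sets, but they are the images of fixed idempotents. Hence $C_g$ is the image of a computable idempotent $\kappa$ of a computable complex of linearized global sets, and $Y\coloneqq\cone(1-\kappa)\cong C_g\oplus\Sigma C_g$ is a valid input that can be computed from $g$. By Theorem~\ref{thm:murphy}(1), the pair $(X_r,Y)$ is a positive instance of (2) if and only if $g$ has no integer root.
\end{proof}

\end{document}
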